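\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cost}{\mathcal C}
\newcommand{\dft}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Polynomial cost of low-mode control for the Euler and Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler and Navier--Stokes equations on the torus are known to be approximately controllable by a force acting on finitely many Fourier modes. We determine the order of growth of the cost. A target resolved at frequency $N$ can be reached with accuracy $\eps$ by a force of size polynomial in $N$ and $1/\eps$, in every dimension and uniformly in the viscosity. For positive viscosity the size is polynomial in $N$ and $\log(1/\eps)$. In dimension two we prove a lower bound of the same form, so that for Sobolev targets the cost lies between two powers of $1/\eps$. As an application, we estimate the measure of small balls for the Navier--Stokes equations with degenerate noise.
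\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid on the torus can be brought arbitrarily close to any velocity field by a force acting on a fixed finite set of Fourier modes. Agrachev and Sarychev \cite{AS05,AS06} discovered this in dimension two. The result was extended to the three-dimensional Navier--Stokes equations by Shirikyan \cite{Sh06,Sh07}, and to the three-dimensional Euler equations by Nersisyan \cite{Ne10}. These theorems leave open how large the force has to be, in terms of the target and of the accuracy $\eps$.

Two analogies suggest a very fast growth. In finite dimension, following a direction generated by Lie brackets costs a power of $1/\eps$ whose exponent grows with the length of the brackets \cite{Je14}, and for a fluid this length tends to infinity with the frequency. For the heat equation with a localized control, the cost of approximating Sobolev targets is exponential in a power of $1/\eps$ \cite{FZ00}. We show that for fluids the cost is polynomial.

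\subsection{Control theoretical setting}

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, with $d\ge2$. We denote by $H^\sigma$ the Sobolev space of real, divergence-free vector fields with zero mean, and by $\|\cdot\|_\sigma$ its norm. We fix an integer $s>d/2+1$ and consider the system
\begin{equation}\label{eq:ns}
 \partial_tu-\nu\Delta u+B(u)=\eta(t),\qquad u(0)=u_0\in H^s,\qquad \eta(t)\in E.
\end{equation}
Here $0\le\nu\le1$, $P$ is the Leray projector, $B(u,v)=P(u\cdot\nabla v)$ and $B(u)=B(u,u)$. The control space $E\subset H^s$ is a finite-dimensional space of trigonometric polynomials. Solutions are always continuous with values in $H^s$. We write $\Pi_N$ for the projection on the wave vectors $|k|\le N$, and $\Pi_N^\perp=1-\Pi_N$.

Set $E_0=E$, and let $E_{j+1}$ be the vector space of those $\xi$ for which both $\xi$ and $-\xi$ have the form
\begin{equation}\label{eq:sat}
 \xi_0-B(\varphi_1)-\dots-B(\varphi_n),\qquad \xi_0,\varphi_1,\dots,\varphi_n\in E_j.
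\end{equation}
Throughout the paper we assume that
\begin{equation}\tag{H}\label{hyp}
 F:=\Pi_2H^s\subset E_j\quad\text{for some }j.
\end{equation}
This follows from the usual saturation condition that $\bigcup_jE_j$ contains all trigonometric polynomials. For $d=2$ it holds for the four-dimensional space with wave vectors $\pm(1,0)$, $\pm(1,1)$, see \cite{AS06,HM06}. For $d=3$, see \cite{N15}.

\subsection{Cost of controllability}

For a given time $T>0$ and $1\le p\le\infty$, define the \emph{cost}
\[
 \cost_p(u_0,u_1,\eps)=\inf\big\{\|\eta\|_{L^p(0,T;E)}\ \big|\ u\text{ exists on }[0,T]\text{ and }\|u(T)-u_1\|_s\le\eps\big\}.
\]
The difficulty of a target $v$ is measured by its \emph{resolution}
\[
 N(v,\eps)=\min\{N\in\mathbb N,\ N\ge1\mid \|\Pi_N^\perp v\|_s\le\eps\}.
\]

The works cited above prove that the cost is finite. They enlarge the control space by induction on $j$, with a limit of large or rapidly oscillating controls at each step. The same is true of the scaling approach of Glatt-Holtz, Herzog and Mattingly \cite{GHM18}. One step at most doubles the available frequency, while its quantitative form (Lemma~\ref{lem:quad} below) raises the cost to a fixed power. Thus the induction by itself leads to bounds that are exponential in a power of the resolution.

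Nersesyan \cite{N21} gave a different proof, based on linearization along a large Euler trajectory. Shirikyan \cite{Sh08} showed that exact controllability fails for the Euler equations. Controls that are also localized in space, a problem raised in \cite{Ag14}, are studied in the recent preprints \cite{P1,P2}. To our knowledge, no polynomial bound for $\cost_p$ was known, even for $d=2$ and a fixed viscosity.

\subsection{Main results}

In the statements below, $\gamma$ and $c$ are positive constants depending only on $d$, $s$ and $E$. The first result is uniform in the viscosity and includes the Euler equations.

\begin{thm}\label{thm:euler}
Let $\nu\in[0,1]$, $T>0$, $R\ge2$ and $0<\eps\le c/(1+T)$. Let $\|u_0\|_s,\|u_1\|_s\le R$, and set $N=\max\{N(u_0,\eps/6),N(u_1,\eps/6)\}$. Then there is a piecewise constant control for which the solution of \eqref{eq:ns} exists on $[0,T]$, satisfies $\|u(T)-u_1\|_s\le\eps$, and
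\[
 \|\eta\|_{L^\infty}+\sup_{[0,T]}\|u\|_s\le\Big(\frac{1+T}{T}\,\frac{RN}{\eps}\Big)^\gamma .
\]
\end{thm}

For positive viscosity, the accuracy enters only through its logarithm, and the low modes can be prescribed exactly.

\begin{thm}\label{thm:ns}
Let $\nu\in(0,1]$, $T>0$, $R\ge2$, $N\ge1$ and $0<\eps\le1/3$. Let $\|u_0\|_s,\|u_1\|_s\le R$. Then there is a piecewise constant control for which the solution of \eqref{eq:ns} exists on $[0,T]$, satisfies
\[
 \Pi_Nu(T)=\Pi_Nu_1,\qquad \|\Pi_N^\perp u(T)\|_s\le\eps,
\]
and
\[
 \|\eta\|_{L^\infty}+\sup_{[0,T]}\|u\|_s\le\Big(\frac{1+T}{\nu T}\,RN\log\frac1\eps\Big)^\gamma .
\]
\end{thm}

In particular, for analytic targets the cost is at most a power of $\log(1/\eps)$. A converse follows from parabolic smoothing.

\begin{thm}\label{thm:lower}
Let $d=2$, $\nu\in(0,1]$, $R\ge2$ and $\|u_0\|_s\le R$. For $\eta\in L^1(0,T;E)$, set $K=(R+\|\eta\|_{L^1})(1+T)/(\nu T)$. Then
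\[
 \|\Pi_N^\perp u(T)\|_s\le K^\gamma\exp(-N/K^\gamma)\qquad\text{for all }N\ge1.
\]
For $d\ge3$ the same holds for solutions defined on $[0,T]$, provided that $R\ge\sup_{[0,T]}\|u\|_s$.
\end{thm}

For the two-dimensional Navier--Stokes equations, these theorems characterize the cost of each target up to powers and logarithms. Indeed, for some $\gamma$ as above and some $C'$ depending also on $\nu,T,R$, they give
\[
 \frac1{C'}\Big(\frac{N(u_1,2\eps)}{\log(1/\eps)}\Big)^{1/\gamma}-R\ \le\ \cost_p(u_0,u_1,\eps)\ \le\ C'\Big(N(u_1,\eps/2)\log\frac1\eps\Big)^{\gamma}
\]
for all $p$, whenever $\|u_0\|_s,\|u_1\|_s\le R$ and $\eps\le1/3$. On Sobolev balls this takes the following form, where the accuracy may also be measured in $L^2$.

\begin{cor}\label{cor:sob}
Let $d=2$. Fix $\nu\in(0,1]$, $T>0$, $u_0\in H^s$, $p\in[1,\infty]$, $\sigma\in[0,s]$ and $r>\sigma$. Let $\cost(\eps)$ be the supremum, over $\|u_1\|_r\le1$, of the infimum of $\|\eta\|_{L^p}$ among the controls with $\|u(T)-u_1\|_\sigma\le\eps$. Then, for all sufficiently small $\eps$,
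\[
 \eps^{-\frac1{\gamma(r-\sigma)}}\le\cost(\eps)\le\eps^{-\frac\gamma{r-\sigma}}.
\]
\end{cor}

We do not determine the optimal exponents, and we prove no lower bound for $\nu=0$.

The upper bounds come from replacing all but boundedly many steps of the induction by a linear mechanism. We create a strong shear flow, add a low mode, and reverse the shear. The background returns to its initial position, while the added mode is left stretched. Polynomially many stretched copies combine into any mode with wave vector $(1,l)$, and a bounded number of quadratic steps then gives all modes. The main analytic point is that errors are not amplified along this long sequence of shears. The use of a large auxiliary trajectory goes back to Coron's return method \cite{Co96}, and was introduced for low-mode forcing in \cite{N21}.

\subsection{Randomly forced flows}

Let $d=2$ and $\nu\in(0,1]$, and take $\eta=\partial_t\mathsf W$, where $\mathsf W$ is a non-degenerate Brownian motion in $E$. Approximate controllability implies that a stationary measure has full support, see \cite{KS12,GHM18}. For Fourier forcing, the stationary measure is unique by \cite{HM06}. Our construction makes the statement about the support quantitative.

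\begin{cor}\label{cor:random}
Let $\mu$ be a stationary measure and let $r>s$. There are $\gamma_1,\gamma_2>0$ such that, for all sufficiently small $\eps$,
\[
 \exp(-\eps^{-\gamma_1})\le\inf_{\|v\|_r\le1}\mu\{u\mid\|u-v\|_s\le\eps\}\le\exp(-\eps^{-\gamma_2}).
\]
\end{cor}

\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:shear} studies the Euler equations linearized at a shear flow. In Section~\ref{sec:schemes} we introduce a class of approximate trajectories and prove their stability. Section~\ref{sec:trans} shows that every smooth translation of the state has polynomial cost. Theorems~\ref{thm:euler} and \ref{thm:ns} are proved in Section~\ref{sec:upper}, and the remaining statements in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

We set $\jap k=\max\{1,|k|\}$ and $\|u\|_\sigma^2=\sum_k\jap k^{2\sigma}|\hat u(k)|^2$, also for fields that are complex, not divergence-free, or of nonzero mean. The associated scalar product is $(\cdot,\cdot)_\sigma$. The projector $P$ is the Fourier multiplier whose symbol $P_k$ is the orthogonal projection on the hyperplane normal to $k$, with $P_0=0$. We let $H^\infty=\bigcap_\sigma H^\sigma$ and
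\[
 m=s+2 .
\]
The letter $C$ denotes constants depending only on $d,s,E$ and on the Sobolev indices displayed. They never depend on $\nu$. When $\Lambda\ge2$, we absorb multiplicative constants into expressions of the form $\Lambda^C$.

We use the classical estimates
\begin{equation}\label{eq:kato}
 \|B(u,v)\|_\sigma\le C\|u\|_\sigma\|v\|_{\sigma+1}\quad(\sigma>d/2),\qquad |(B(w,y),y)_s|\le C_1\|w\|_s\|y\|_s^2 .
\end{equation}
In the second one, $w$ is divergence-free with arbitrary mean, $y\in H^{s+1}$, and we fix $C_1\ge1$. We also use the local theory of \eqref{eq:ns}, see \cite{Ka72,MB02}. For $u_0\in H^s$ and $\eta\in L^1(0,T;E)$ there is a unique maximal solution. It continues as long as $\|u\|_s$ is bounded, it is smooth in space if $u_0$ is, and it depends continuously on $(u_0,\eta)$. When $\eta=0$,
\begin{equation}\label{eq:energy}
 \frac12\frac d{dt}\|u\|_s^2+\nu\|u\|_{s+1}^2\le C_1\|u\|_s^3 .
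\end{equation}

\section{Linearization at shear flows}\label{sec:shear}

A \emph{shear} is one of the fields $\zeta=\cos(x_j)\,\ee_i$ with $i\ne j$, where $\ee_1,\dots,\ee_d$ is the canonical basis. It belongs to $F$, and satisfies $B(\zeta)=0$ and $\Delta\zeta=-\zeta$. We set
\[
 Au=B(\zeta,u)+B(u,\zeta),\qquad G(\theta)=e^{-\theta A},\quad\theta\in\mathbb R.
\]
In this section we take, without loss of generality, $\zeta=g(x_2)\ee_1$ with $g=\cos$.

\subsection{Polynomial bounds}

The first lemma relies on the conserved quadratic form of Arnold's stability theorem \cite{Ar65}.

\begin{lem}\label{lem:group}
For every integer $\sigma\ge2$, we have $\|G(\theta)\|_{H^\sigma\to H^\sigma}\le C\jap\theta^C$.
\end{lem}

\begin{proof}
The field $u=G(\theta)u(0)$ solves
\begin{equation}\label{eq:lin}
 \partial_\theta u+g\,\partial_1u=-g'u_2\ee_1-\nabla p,\qquad\Delta p=-2g'\partial_1u_2.
\end{equation}
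The right-hand side of the first equation has Sobolev norm of order $\sigma$ at most $C\|u_2\|_\sigma$. The group generated by $g\partial_1$ is a composition with $x\mapsto x\pm\theta g(x_2)\ee_1$, and has norm at most $C\jap\theta^\sigma$. Hence $G$ is well defined, and by Duhamel's formula it suffices to bound $\|u_2\|_\sigma$.

Let $\phi=\Delta u_2$. Since $g''=-g$, equation \eqref{eq:lin} gives
\begin{equation}\label{eq:rayleigh}
 \partial_\theta\phi+g\,\partial_1(\phi+u_2)=0 .
\end{equation}
Testing against $\phi+u_2=(1+\Delta^{-1})\phi$ shows that
\[
 \mathcal Q=\sum_k|k|^2(|k|^2-1)|\hat u_2(k)|^2
\]
is conserved. This controls the $H^2$ norm of the modes of $u_2$ with $|k|>1$. For $|k|=1$, equation \eqref{eq:rayleigh} gives $|\partial_\theta\hat\phi(k)|\le\|\phi+u_2\|_0\le\mathcal Q^{1/2}$. Thus $\|u_2(\theta)\|_2\le C\jap\theta\|u(0)\|_2$.

Finally, view \eqref{eq:rayleigh} as a transport equation for $\phi$ with source $-g\partial_1u_2$, and estimate it in the norm of order $\sigma-1$. We get
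\[
 \|u_2(\theta)\|_{\sigma+1}\le C\jap\theta^{\sigma}\Big(\|u_2(0)\|_{\sigma+1}+\sup_{|\theta'|\le|\theta|}\|u_2(\theta')\|_\sigma\Big),
\]
and the claim follows by induction on $\sigma$.
\end{proof}

For a smooth divergence-free field $w$ with arbitrary mean, let $X_w=w\cdot\nabla$ and $D_w=PX_w$. The next lemma says that energy estimates survive conjugation by $G$, without loss of derivatives.

\begin{lem}\label{lem:conj}
There is $\kappa\ge1$ such that $\|G(\theta)\|_{H^s\to H^s}\le C\jap\theta^\kappa$ and, for all $y\in H^\infty$,
\begin{align}
 |(G(-\theta)D_wG(\theta)y,y)_s|&\le C\jap\theta^\kappa\|w\|_s\|y\|_s^2,\label{eq:conj1}\\
 (G(-\theta)\Delta G(\theta)y,y)_s&\le C\jap\theta^\kappa\|y\|_s^2.\label{eq:conj2}
\end{align}
\end{lem}

\begin{proof}
In this proof, operator norms refer to $\|\cdot\|_s$. The Fourier kernel of $[P,X_w]$ is $\ii(\hat w(k-l)\cdot l)(P_k-P_l)$. Since $|l|\,|P_k-P_l|\le C\min\{|l|,|k-l|\}$, we have
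\[
 \jap k^s|l|\,|P_k-P_l|\le C\big(\jap{k-l}^s|l|+\jap l^s|k-l|\big).
\]
Young's inequality and $s>d/2+1$ then give $\|[P,X_w]\|\le C\|w\|_s$. With $P'=1-P$, the same bound holds for $PX_wP'=[P,X_w]P'$ and $P'X_wP=-P'[P,X_w]$.

Let $S$ be the multiplication operator $u\mapsto u\cdot\nabla\zeta$, so that $A=P(X_\zeta+S)$. Set $[\zeta,w]=\zeta\cdot\nabla w-w\cdot\nabla\zeta$ and $\mathcal R_w=[A,D_w]-D_{[\zeta,w]}$. On the range of $P$,
\[
 \mathcal R_w=-PX_\zeta P'X_w+PX_wP'X_\zeta+P[S,X_w]-PSP'X_w+PX_wP'S .
\]
The commutator $[S,X_w]$ is a multiplication by a matrix whose entries are those of $-w\cdot\nabla(\nabla\zeta)$. Using $P'^2=P'$ in the first two terms, we conclude that $\|\mathcal R_w\|\le C\|w\|_s$.

The solution of $\partial_\theta w_\theta=[\zeta,w_\theta]$ with $w_0=w$ is
\[
 w_\theta(x)=(w-\theta g'w_2\ee_1)(x+\theta g(x_2)\ee_1),
\]
where $w_2$ stands for the second component of $w$. It is divergence-free, and $\|w_\theta\|_s\le C\jap\theta^{s+1}\|w\|_s$. Differentiating $G(-\theta')D_{w_{\theta-\theta'}}G(\theta')$ with respect to $\theta'$, we obtain
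\[
 G(-\theta)D_wG(\theta)=D_{w_\theta}+\int_0^\theta G(-\theta')\,\mathcal R_{w_{\theta-\theta'}}\,G(\theta')\,d\theta'.
\]
Now \eqref{eq:conj1} follows from \eqref{eq:kato} and Lemma~\ref{lem:group}.

Since $\partial_j=D_{\ee_j}$, the operator $Y_j=G(-\theta)\partial_jG(\theta)$ satisfies $|(Y_jy,y)_s|\le L\|y\|_s^2$, with $L=C\jap\theta^C$. By polarization, $|(Y_jy',y)_s+(y',Y_jy)_s|\le2L\|y\|_s\|y'\|_s$. The choice $y'=Y_jy$ gives
\[
 (Y_j^2y,y)_s\le-\|Y_jy\|_s^2+2L\|y\|_s\|Y_jy\|_s\le L^2\|y\|_s^2 .
\]
Summing over $j$ and enlarging $\kappa$ proves \eqref{eq:conj2}.
\end{proof}

\subsection{The orbit of a low mode}

For $l\ge0$, let $\psi_l$ be the complex divergence-free field with zero mean that takes values in the span of $\ee_1,\ee_2$, depends only on $(x_1,x_2)$, and has vorticity $e^{\ii(x_1+lx_2)}$. The real and imaginary parts of $\psi_0$ and $\psi_1$ belong to $F$. We recover $\psi_l$ from the orbit of $\psi_1$ through the three-term recurrence familiar from the work of Meshalkin and Sinai \cite{MS61}.

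\begin{lem}\label{lem:orbit}
For every $l\ge1$ there are complex numbers $\beta$ and $(\beta_n)_{n\in\mathbb Z}$ such that
\[
 \psi_l=\beta\psi_0+\sum_{n\in\mathbb Z}\beta_nG(n)\psi_1,\qquad|\beta|+\sum_{n\in\mathbb Z}\jap n|\beta_n|\,\|G(n)\|_{H^m\to H^m}\le Cl^C.
\]
\end{lem}

\begin{proof}
On planar fields, $A$ acts on the vorticity by $\omega\mapsto g\,\partial_1(1+\Delta^{-1})\omega$. Hence $A\psi_0=0$ and
\[
 A\psi_l=\frac{\ii c_l}2(\psi_{l-1}+\psi_{l+1}),\qquad c_l=\frac{l^2}{1+l^2},\quad l\ge1.
\]
The closed span of the $\psi_l$ in the norm $\|\cdot\|_m$ is invariant, and $A$ is bounded on it. The map $\sum_{l\ge0}\omega_l\psi_l\mapsto(\omega_l)_{l\ge1}\in\ell^2$ is continuous on this span and has kernel $\mathbb C\psi_0$. It intertwines $A$ with $\ii J$, where
\[
 J\delta_l=\frac{c_l}2(\delta_{l-1}+\delta_{l+1}).
\]
Here $(\delta_l)_{l\ge1}$ is the canonical basis and $\delta_0=0$. For the equivalent norm $(\sum c_l|\omega_l|^2)^{1/2}$, the operator $J$ is self-adjoint with spectrum in $[-1,1]$.

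We have $\delta_l=Q_l(J)\delta_1$, where the polynomials $Q_l$ are defined by
\[
 Q_0=0,\qquad Q_1=1,\qquad Q_{l+1}=2x(1+l^{-2})Q_l-Q_{l-1}.
\]
Let $\mathsf U_n$ be the Chebyshev polynomials of the second kind, so that $|\mathsf U_n|\le n+1$ on $[-1,1]$. Variation of constants gives
\[
 Q_l=\mathsf U_{l-1}+\sum_{j=1}^{l-1}\frac{2x}{j^2}\,\mathsf U_{l-j-1}Q_j .
\]
Thus $b_l=l^{-1}\max_{[-1,1]}|Q_l|$ satisfies $b_l\le1+\sum_{j<l}2b_j/j$. It follows that $b_l\le\prod_{j<l}(1+2/j)\le l^2$.

Fix an integer $q$ with $\|G(n)\|_{H^m\to H^m}\le C\jap n^{q-3}$. By Markov's inequality, the derivatives of $Q_l$ up to order $q$ are bounded by $l^{2q+3}$ on $[-1,1]$. Extend $Q_l|_{[-1,1]}$ to a $2\pi$-periodic function with $C^q$ norm at most $Cl^{2q+3}$, and write this function as $\sum_n\beta_ne^{-\ii nx}$. Then $|\beta_n|\le Cl^{2q+3}\jap n^{-q}$, which gives the bound on the series. By the spectral theorem, $\sum_n\beta_ne^{-\ii nJ}\delta_1=\delta_l$. Therefore $\sum_n\beta_nG(n)\psi_1=\psi_l-\beta\psi_0$ for some $\beta$. Since $\psi_0$ and $\psi_l$ are orthogonal, $|\beta|$ is at most the norm $\|\cdot\|_m$ of this sum.
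\end{proof}

\section{Approximate trajectories}\label{sec:schemes}

\subsection{Stability}

We consider paths that may follow a large shear, provided that the accumulated shearing is undone before another shear is used.

\begin{defn}
A \emph{scheme} from $v$ to $v'$, of duration $\tau$, consists of the following data on $[0,\tau]$:
\begin{enumerate}
\item a continuous, piecewise $C^1$ path $U$ in $H^\infty$, with $U(0)=v$ and $U(\tau)=v'$;
\item a piecewise constant control $\eta$ with values in $E$;
\item a piecewise continuous real function $a$ whose primitive $\theta(t)=\int_0^ta$ vanishes at $\tau$;
\item a piecewise constant choice of a shear $\zeta(t)$, which changes only at times where $\theta=0$.
\end{enumerate}
Set $W=U-a\zeta$ and $f=\partial_tU-\nu\Delta U+B(U)-\eta$. The \emph{defect} and the \emph{size} of the scheme are, respectively,
\[
 \dft=\int_0^\tau\jap\theta^{2\kappa}\big(1+\|W\|_{s+1}+\|f\|_s\big)\,dt\qquad\text{and}\qquad\sup_{[0,\tau]}\big(\|U\|_m+\|\eta\|_s+|\theta|\big).
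\]
The scheme is \emph{plain} if $a\equiv0$. In that case $\zeta$ plays no role.
\end{defn}

The duration is at most the defect. Schemes can be concatenated, and then the defects add up, while the size is the largest of the sizes.

\begin{prop}\label{prop:stab}
There is $C_0\ge2$ with the following property. Consider a scheme from $v$ to $v'$ with defect $\dft\le1/C_0$ and size at most $M$, where $M\ge2$. If $\|u_0-v\|_s\le1$, then the solution of \eqref{eq:ns} with the control of the scheme exists on $[0,\tau]$, and
\[
 \|u(\tau)-v'\|_s\le\|u_0-v\|_s+C_0\dft,\qquad\sup_{[0,\tau]}\|u\|_s\le M^C.
\]
\end{prop}

\begin{proof}
By density, continuous dependence and the continuation criterion, we may assume that $u_0$ is smooth. Let $A$ and $G$ refer to the current shear $\zeta(t)$. The difference $z=u-U$ satisfies
\[
 \partial_tz+aAz=\nu\Delta z-D_{W+z}z-B(z,W)-f .
\]
The field $y=G(-\theta)z$ is continuous in time, because $\theta=0$ whenever the shear changes. It solves
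\[
 \partial_ty=G(-\theta)\big(\nu\Delta-D_{W+z}\big)G(\theta)y-G(-\theta)\big(B(z,W)+f\big).
\]
By Lemma~\ref{lem:conj} and \eqref{eq:kato}, and since $\|z\|_s\le C\jap\theta^\kappa\|y\|_s$,
\[
 \frac d{dt}\|y\|_s\le C\jap\theta^{2\kappa}\Big(\big(1+\|W\|_{s+1}+\|y\|_s\big)\|y\|_s+\|f\|_s\Big).
\]
As long as $\|y\|_s\le3$, the right-hand side is at most a constant $C_0$ times the integrand of $\dft$. Hence $\|y(t)\|_s\le\|y(0)\|_s+C_0\dft\le2$ throughout the interval of existence. This bounds $\|u\|_s$ by $M+CM^\kappa$, so the solution exists up to time $\tau$. Finally, $y=z$ at $t=0$ and at $t=\tau$.
\end{proof}

\subsection{Moves}

We need families of schemes that translate the state by a prescribed field, with a control that does not depend on the starting point.

\begin{defn}
Let $\xi\in H^\infty$ and $\Lambda\ge2$. A \emph{$\Lambda$-move along $\xi$} is a number $\tau>0$ together with a continuous map $[0,1]\ni\alpha\mapsto\eta_\alpha\in L^1(0,\tau;E)$ having the following property. For all $\alpha$ and all $v\in H^\infty$ with $\|v\|_m\le\Lambda$, the function $\eta_\alpha$ is the control of a scheme from $v$ to $v+\alpha\xi$ with defect at most $1/\Lambda$. The move is plain, or has size at most $M$, if these schemes can be chosen so.

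Let $\mathcal X\subset H^\infty$ be invariant under multiplication by real numbers. We say that $\mathcal X$ is \emph{available} if there is $\gamma$ such that, for all $\nu\in[0,1]$ and $\Lambda\ge2$, every $\xi\in\mathcal X$ with $\|\xi\|_m\le\Lambda$ has a $\Lambda$-move of size at most $\Lambda^\gamma$. It is \emph{plainly available} if these moves can be taken plain.
\end{defn}

A finite union of available sets is available. The following lemma deals with sums and small remainders.

\begin{lem}\label{lem:sum}
Let $\xi=\xi_1+\dots+\xi_n+\rho$ in $H^\infty$, with $n\ge1$ and $\|\rho\|_s\le1/(2\Lambda)$. Let $\Lambda'\ge4n\Lambda+\|\xi\|_m+\sum_i\|\xi_i\|_m$. If each $\xi_i$ has a (plain) $\Lambda'$-move of size at most $M$, then $\xi$ has a (plain) $\Lambda$-move of size at most $\max\{M,\Lambda'\}$.
\end{lem}

\begin{proof}
Concatenate the $n$ moves, all with parameter $\alpha$. The intermediate points have $H^m$ norm at most $\Lambda'$, and the total defect is at most $1/(4\Lambda)$. Then join the final point $v_*$ to $v_*+\alpha\rho$ by the plain scheme $U=v_*+(t/\tau')\alpha\rho$ with zero control. Here $\|U\|_m\le\Lambda'$, so the defect is at most $\|\rho\|_s+C\tau'\Lambda'^2$. For small $\tau'$ this is at most $3/(4\Lambda)$.
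\end{proof}

Next we give a quantitative form of one step of the saturation procedure of \cite{AS05,Sh06,GHM18}.

\begin{lem}\label{lem:quad}
Let $\mathcal X$ be (plainly) available, and let $\mathcal Y\subset H^\infty$ be invariant under multiplication by real numbers. Assume that there is $q$ such that, for all $\Lambda\ge2$, every $\xi\in\mathcal Y$ with $\|\xi\|_m\le\Lambda$ can be written as
\[
 \xi=\sum_{i=1}^n\big(\xi_i-B(\varphi_i+\varphi_i')\big)+\rho,\qquad n\le\Lambda^q,\quad\|\rho\|_s\le\frac1{2\Lambda},
\]
where $\xi_i,\varphi_i,\varphi_i'\in\mathcal X$ have $H^{m+1}$ norm at most $\Lambda^q$. Then $\mathcal Y$ is (plainly) available.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:sum}, applied with $\Lambda'$ a fixed power of $\Lambda$, it suffices to prove the following claim. If $\varphi,\varphi'\in\mathcal X$ have $H^{m+1}$ norm at most $\Lambda$ and $\chi=\varphi+\varphi'$, then $-B(\chi)$ has a (plain) $\Lambda$-move whose size is at most a fixed power of $\Lambda$.

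Let $\lambda\ge1$ and $\|v\|_m\le\Lambda$. Consider the plain scheme with zero control
\[
 U=\lambda\sqrt\alpha\,\chi+V,\qquad V=v-\lambda^2t\,\alpha B(\chi),\qquad0\le t\le\lambda^{-2}.
\]
We have $\|V\|_m\le C\Lambda^2$. The terms of order $\lambda^2$ cancel in $f$, and
\[
 f=-\nu\Delta U+\lambda\sqrt\alpha\,\big(B(\chi,V)+B(V,\chi)\big)+B(V).
\]
Thus the defect is at most $C\Lambda^4/\lambda$. Choose $\lambda=C\Lambda^5$ so that it is at most $1/(5\Lambda)$.

Precede this scheme by $\Lambda'$-moves along $\lambda\varphi$ and $\lambda\varphi'$, and follow it by $\Lambda'$-moves along $-\lambda\varphi$ and $-\lambda\varphi'$. Use the parameter $\sqrt\alpha$ in all four, and take $\Lambda'=C\lambda\Lambda^2$. The result goes from $v$ to $v-\alpha B(\chi)$ and has defect at most $1/\Lambda$. Its duration is independent of $v$ and $\alpha$, and its control is independent of $v$ and continuous in $\alpha$. Its size is at most a fixed power of $\Lambda'$.
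\end{proof}

\begin{cor}\label{cor:F}
The space $F$ is plainly available.
\end{cor}

\begin{proof}
For $\xi\in E$ with $\|\xi\|_m\le\Lambda$, take $U=v+(t/\tau)\alpha\xi$ and $\eta_\alpha=\alpha\xi/\tau$. The defect is at most $C\tau\Lambda^2$, so the choice $\tau=1/(C\Lambda^3)$ shows that $E$ is plainly available.

Assume that $E_j$ is plainly available. Fix a basis of the finite-dimensional space $E_{j+1}$, and fix representations \eqref{eq:sat} of its elements and of their opposites. Multiplying \eqref{eq:sat} by $b\ge0$ replaces $\xi_0$ by $b\xi_0$ and $\varphi_i$ by $\sqrt b\,\varphi_i$. Hence Lemma~\ref{lem:quad} applies to $\mathcal X=E_j$ and $\mathcal Y=E_{j+1}$. By \eqref{hyp}, finitely many steps suffice.
\end{proof}

\section{Cost of translations}\label{sec:trans}

The aim of this section is the following result.

\begin{thm}\label{thm:avail}
The whole space $H^\infty$ is available.
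\end{thm}

We start with the reversed shear described in the introduction.

\begin{lem}\label{lem:echo}
Let $\zeta$ be a shear and $\Lambda\ge2$. If $\xi\in F$, $\|\xi\|_m\le\Lambda$ and $|\theta_0|\le\Lambda$, then $G(\theta_0)\xi$ has a $\Lambda$-move of size at most $\Lambda^C$.
\end{lem}

\begin{proof}
If $\dot a=-\nu a$ and $\dot\theta=a$, then for any fixed $V\in H^\infty$ the path $U=a\zeta+W$, with $W=G(\theta)V$, satisfies
\begin{equation}\label{eq:flight}
 \partial_tU-\nu\Delta U+B(U)=-\nu\Delta W+B(W).
\end{equation}
Let $0<h\le1$, and define $b$ by $b\int_0^he^{-\nu t}\,dt=-\theta_0$. Then $|b|\le3\Lambda/h$. Given $\|v\|_m\le\Lambda$, set $v_\alpha=v+\alpha G(\theta_0)\xi$, and perform the following steps, with $t$ counted from the start of each step.
\begin{enumerate}
\item Go from $v$ to $b\zeta+v$ by a plain $\Lambda'$-move.
\item For a time $h$, follow $U=a\zeta+G(\theta)v$ with $a=be^{-\nu t}$ and zero control. The variable $\theta$ goes from $0$ to $-\theta_0$.
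\item Keeping $a=0$, add $\alpha\xi$ and then $-b(1+e^{-\nu h})\zeta$ by plain $\Lambda'$-moves. The point reached is $-b\zeta+G(-\theta_0)v_\alpha$.
\item For a time $h$, follow $U=a\zeta+G(\theta)v_\alpha$ with $a=-be^{-\nu t}$ and zero control. The variable $\theta$ returns to $0$.
\item Add $be^{-\nu h}\zeta$ by a plain $\Lambda'$-move.
\end{enumerate}
This is a scheme from $v$ to $v_\alpha$.

In steps (2) and (4), Lemma~\ref{lem:group} gives $\|W\|_m\le\Lambda^C$, independently of $h$. By \eqref{eq:flight}, these steps contribute at most $h\Lambda^C$ to the defect. Choose $h$ to be a fixed negative power of $\Lambda$ that makes this at most $1/(2\Lambda)$.

All the endpoints and increments in steps (1), (3) and (5) now have $H^m$ norm at most $\Lambda^C$. If $\Lambda'$ is a large enough fixed power of $\Lambda$, the four plain moves exist by Corollary~\ref{cor:F}. They contribute at most $4\Lambda^{2\kappa}/\Lambda'\le1/(2\Lambda)$ to the defect. The size is at most $\Lambda^C$. Only the move along $\xi$ has a control depending on $\alpha$, and this dependence is continuous.
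\end{proof}

A \emph{mode} is a complex field $b\,e^{\ii k\cdot x}$, with $k\in\mathbb Z^d\setminus\{0\}$, $b\in\mathbb C^d$ and $b\cdot k=0$. It is \emph{planar} if $k$ lies in a coordinate plane and $b$ is a multiple of $k^\perp$, the rotation of $k$ by $\pi/2$ in that plane. It is an \emph{axis mode} if, moreover, one of the two coordinates of $k$ in the plane equals $\pm1$. A set of modes is called available if the set of their real parts is. Note that, for a mode $\psi$ with wave vector $k$,
\begin{equation}\label{eq:negl}
 \|\Re\psi\|_m\le\Lambda\ \text{ and }\ |k|\ge2\Lambda\quad\Longrightarrow\quad\|\Re\psi\|_s\le\frac1{2\Lambda}.
\end{equation}
Such a field can be treated as a remainder in Lemmas~\ref{lem:sum} and \ref{lem:quad}.

\begin{prop}\label{prop:axis}
The set of axis modes is available.
\end{prop}

\begin{proof}
Let $\xi$ be the real part of an axis mode, with $\|\xi\|_m\le\Lambda$. Up to complex conjugation, a permutation of the coordinates and the reflection $x_2\mapsto-x_2$, we have $\xi=\Re(z\psi_l)$ with $l\ge0$ and $|z|\le C\Lambda$. We use these symmetries only to transfer Lemma~\ref{lem:orbit}, which is possible because they preserve $F$ and the relevant shears.

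By Corollary~\ref{cor:F} and \eqref{eq:negl}, we may assume that $1\le l\le2\Lambda$. Lemma~\ref{lem:orbit} then gives
\[
 \xi=\Re(z\beta\psi_0)+\sum_{|n|\le n_0}G(n)\Re(z\beta_n\psi_1)+\rho,\qquad\|\rho\|_m\le\frac{\Lambda^C}{n_0}.
\]
The fields $\Re(z\beta\psi_0)$ and $\Re(z\beta_n\psi_1)$ lie in $F$ and have norm at most $\Lambda^C$. Take $n_0$ to be a fixed power of $\Lambda$, large enough that $\|\rho\|_s\le1/(2\Lambda)$. The claim follows from Lemmas~\ref{lem:echo} and \ref{lem:sum}.
\end{proof}

\begin{prop}\label{prop:modes}
The set of all modes is available.
\end{prop}

\begin{proof}
Extend $\widetilde B(\varphi,\varphi')=B(\varphi,\varphi')+B(\varphi',\varphi)$ bilinearly to complex fields. For two modes with $k=p+q$,
\begin{equation}\label{eq:triad}
 \widetilde B(b\,e^{\ii p\cdot x},b'e^{\ii q\cdot x})=\ii P_k\big((b\cdot q)b'+(b'\cdot p)b\big)e^{\ii k\cdot x}.
\end{equation}
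The operator $B$ vanishes on the real and imaginary parts of a mode. Therefore, for any two modes,
\[
 \Re\widetilde B(\varphi,\varphi')=-B(\Re\varphi-\Re\varphi')-B(\Im\varphi+\Im\varphi').
\]

Let $\mathcal S$ and $\mathcal S'$ be sets of modes invariant under multiplication by complex numbers. Say that $\mathcal S$ \emph{generates} $\mathcal S'$ if every $\psi\in\mathcal S'$, with wave vector $k$, is a sum of at most two terms $\widetilde B(\varphi,\varphi')$, where $\varphi,\varphi'\in\mathcal S$ have norm $\|\cdot\|_{m+1}$ at most $C|k|^C(1+\|\psi\|_m)$. By \eqref{eq:negl} and Lemma~\ref{lem:quad}, if $\mathcal S$ is available and generates $\mathcal S'$, then $\mathcal S'$ is available. We apply this $d$ times. In each case the wave vectors $p,q$ have length at most $C|k|$, and the coefficient given by \eqref{eq:triad} is at least a fixed negative power of $|k|$, so the norm condition holds.

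\emph{Step 1. Axis modes generate planar modes.} In the plane under consideration, write $k=(k_1,k_2)$, with $k_1\ne0$ after exchanging the coordinates if necessary. Choose $\sigma=\pm1$ such that $|k_1-\sigma|\ne|k_2-1|$, and set $p=(\sigma,k_2-1)$ and $q=(k_1-\sigma,1)$. Then $|p|\ne|q|$, and $p^\perp\cdot q=\sigma-(k_1-\sigma)(k_2-1)$ is a nonzero integer. By \eqref{eq:triad},
\[
 \widetilde B(p^\perp e^{\ii p\cdot x},q^\perp e^{\ii q\cdot x})=\ii\,(p^\perp\cdot q)\,\frac{|q|^2-|p|^2}{|k|^2}\,k^\perp e^{\ii k\cdot x}.
\]

\emph{Step 2. Planar modes and modes with $|k|=1$ generate all modes whose wave vector lies in a coordinate plane.} Modes with $|k|=1$ are available by Corollary~\ref{cor:F}. The component of the amplitude in the plane is covered by Step~1. Let $b$ be orthogonal to the plane. Choose a basis vector $q$ of the plane that is not parallel to $k$, and set $p=k-q$. Then
\[
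 \widetilde B(p^\perp e^{\ii p\cdot x},b\,e^{\ii q\cdot x})=\ii\,(k^\perp\cdot q)\,b\,e^{\ii k\cdot x},
\]
and $k^\perp\cdot q$ is a nonzero integer.

\emph{Step 3. For $n\ge3$, modes whose wave vector has fewer than $n$ nonzero coordinates generate those with $n$.} Let $k_j$ be a nonzero coordinate of least modulus, and set $q=k_j\ee_j$ and $p=k-q$. Then $p\perp q$ and $|p|>|q|$. For $b$ orthogonal to $p$ and $q$,
\[
 \widetilde B(q\,e^{\ii p\cdot x},b\,e^{\ii q\cdot x})=\ii|q|^2b\,e^{\ii k\cdot x},\qquad
 \widetilde B(q\,e^{\ii p\cdot x},p\,e^{\ii q\cdot x})=\ii(|q|^2-|p|^2)(P_kp)\,e^{\ii k\cdot x}.
\]
Here $|P_kp|=|p||q|/|k|\ge1/|k|$. The vectors $b$, together with $P_kp$, span the hyperplane normal to $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avail}]
Let $\|\xi\|_m\le\Lambda$. Then $\|\Pi_{2\Lambda}^\perp\xi\|_s\le1/(2\Lambda)$. Moreover, $\Pi_{2\Lambda}\xi$ is a sum of at most $(5\Lambda)^d$ real parts of modes, each of $H^m$ norm at most $\Lambda$. Apply Proposition~\ref{prop:modes} and Lemma~\ref{lem:sum}.
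\end{proof}

\section{Upper bounds}\label{sec:upper}

Theorem~\ref{thm:avail} and Proposition~\ref{prop:stab} immediately give the following.

\begin{cor}\label{cor:steer}
Let $\Lambda\ge C_0$, and let $v,v'\in H^\infty$ satisfy $\|v\|_m\le\Lambda$ and $\|v'-v\|_m\le\Lambda$. There is a piecewise constant control of duration $\tau\le1/\Lambda$ such that, whenever $\|u_0-v\|_s\le1$,
\[
 \|u(\tau)-v'\|_s\le\|u_0-v\|_s+\frac{C_0}\Lambda,\qquad\|\eta\|_{L^\infty}+\sup_{[0,\tau]}\|u\|_s\le\Lambda^C.
\]
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
Let $\delta=\eps/6$, and choose $c$ so that $4\delta\le1$ and $4C_1\delta T\le1$. Set $v_i=\Pi_Nu_i$ and
\[
 \Lambda=\max\{RN^2,\ 2/T,\ C_0/\delta\}.
\]
Then $\|v_i\|_m\le\Lambda$ and $\|u_i-v_i\|_s\le\delta$. Corollary~\ref{cor:steer} provides a control from $v_0$ to $0$ and a control from $0$ to $v_1$, each of duration at most $T/2$. Apply the first at the beginning of $[0,T]$ and the second at the end, with $\eta=0$ in between.

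After the first control, $\|u\|_s\le2\delta$. By \eqref{eq:energy}, $\|u\|_s\le4\delta$ during the free evolution. After the second control, $\|u(T)-v_1\|_s\le5\delta$, so that $\|u(T)-u_1\|_s\le\eps$. The bound on $\eta$ and $u$ is $\Lambda^C$, which has the required form.
\end{proof}

For $\nu>0$, we aim at a state from which the free evolution removes the high-frequency error. Such states are found by a two-point problem of Lyapunov--Perron type, as in the theory of inertial manifolds \cite{FST88}. No spectral gap is needed, because the time interval is short.

\begin{lem}\label{lem:bvp}
There is $C_2$ with the following property. Let $\nu\in(0,1]$, $R\ge2$, $L\ge1$ and $N_0\ge\max\{1,C_2R/\nu\}$. Set $N_1=LN_0$ and $\tau=1/(\nu N_0N_1)$. Let $v\in\Pi_{N_0}H^s$ and $y\in\Pi_{N_1}^\perp H^s$ have norm at most $R$. Then there is a solution $u^y$ of the unforced equation on $[0,\tau]$ such that
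\[
 \Pi_{N_1}^\perp u^y(0)=y,\qquad\Pi_{N_1}u^y(\tau)=v,\qquad\sup_{[0,\tau]}\|u^y\|_s\le4R,\qquad\|\Pi_{N_1}^\perp u^y(\tau)\|_s\le4Re^{-L}.
\]
Moreover, $u^y(0)$ depends continuously on $y$.
\end{lem}

\begin{proof}
Let $\Omega_t$ be the Fourier multiplier with symbol $\exp(\nu tN_1\min\{|k|,N_1\})$. Equip $C([0,\tau];H^s)$ with the equivalent norm $\|u\|_*=\sup_t\|\Omega_tu(t)\|_s$. The symbol is submultiplicative in $k$, so
\[
 \|\Omega_tB(u,u')\|_{s-1}\le C\|\Omega_tu\|_s\|\Omega_tu'\|_s .
\]
We look for a fixed point of
\begin{align*}
 u(t)={}&e^{\nu t\Delta}y-\int_0^te^{\nu(t-t')\Delta}\Pi_{N_1}^\perp B(u(t'))\,dt'\\
 &+e^{\nu(t-\tau)\Delta}v+\int_t^\tau e^{\nu(t-t')\Delta}\Pi_{N_1}B(u(t'))\,dt'.
\end{align*}
Since $\nu\tau N_0N_1=1$, the sum of the two terms involving $y$ and $v$ has norm at most $(1+e^2)^{1/2}R\le3R$.

Let $h=|t-t'|$. The symbol of $\Omega_te^{\nu(t-t')\Delta}\Omega_{t'}^{-1}$ is $e^{-\nu h(|k|^2-N_1^2)}$ in the first integral, and $e^{-\nu h|k|(N_1-|k|)}$ in the second. Both are at most $1$ on the relevant frequencies, and the first is at most $e^{-3\nu h|k|^2/4}$ for $|k|\ge2N_1$. The corresponding operators from $H^{s-1}$ to $H^s$ thus have norm at most $2N_1+(\nu h)^{-1/2}$. Hence the integral terms define a bilinear map of norm at most
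\[
 C\big(N_1\tau+\sqrt{\tau/\nu}\big)\le\frac C{\nu N_0}.
\]
If $C_2$ is large, we get a contraction of the ball $\|u\|_*\le4R$, uniformly in $y$. Its fixed point solves the equation with the stated boundary conditions and is continuous in $y$. The last bound follows because $\Omega_\tau=e^L$ on the frequencies $|k|>N_1$.
\end{proof}

As in \cite{AS06,Sh07}, exactness in a projection will come from a fixed point theorem.

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
Let $K=(1+T)(\nu T)^{-1}RN\log(1/\eps)$, so that $K\ge2$.

\emph{Step 1. Reaching a small ball.} Let $t_0=\min\{T/6,1/(2C_1R)\}$. By \eqref{eq:energy}, the unforced solution satisfies $\|u\|_s\le2R$ on $[0,t_0]$, and $\nu\int_0^{t_0}\|u\|_{s+1}^2\,dt\le5R^2$. Hence $\|u(t_1)\|_{s+1}\le K^C$ for some $t_1\le t_0$. With $\delta=\nu/(2C_1)$, this gives $N':=N(u(t_1),\delta)\le K^C$.

From time $t_1$, apply Corollary~\ref{cor:steer} with $v=\Pi_{N'}u(t_1)$, $v'=0$ and $\Lambda=\max\{2RN'^2,6/T,C_0/\delta\}$. By time $T/3$ the solution has entered the ball $\|u\|_s\le\nu/C_1$. This ball is invariant under the free evolution by \eqref{eq:energy}, and its radius is at most $1$.

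\emph{Step 2. A continuous family of controls.} Set
\[
 v=\Pi_Nu_1,\qquad N_0=\max\{N,\ C_2R/\nu,\ 3/(\nu T)\},\qquad L=\log(4R/\eps),
\]
and let $N_1$ and $\tau$ be as in Lemma~\ref{lem:bvp}. Then $N_1\le K^C$ and $\tau\le T/3$. Let $\mathcal B$ be the closed ball of radius $r_0=4R+2$ in $\Pi_{N_1}H^s$. Let $b_1,\dots,b_n$ be an orthonormal basis of this space, so that $n\le K^C$. Put $\Lambda=\max\{r_0N_1^2,2nC_0,6n/T\}$.

For $\xi=\sum_i\xi_ib_i\in\mathcal B$, concatenate the $\Lambda$-moves along $r_0b_i$ and $-r_0b_i$ given by Theorem~\ref{thm:avail}. Their parameters are $\xi_i^+/r_0$ and $\xi_i^-/r_0$, where $\xi_i^\pm$ are the positive and negative parts of $\xi_i$. All intermediate points lie in $\mathcal B$, and thus have $H^m$ norm at most $\Lambda$. We obtain a scheme from $0$ to $\xi$ with defect at most $1/C_0$ and size at most $K^C$. Its duration $\tau'\le T/3$ does not depend on $\xi$, and its control depends continuously on $\xi$.

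After Step~1, let the solution evolve freely until time $T-\tau-\tau'$, and then apply this control. Denote by $\Phi(\xi)$ the state at time $T-\tau$. The map $\Phi$ is continuous, and $\|\Phi(\xi)-\xi\|_s\le2$ by Proposition~\ref{prop:stab}.

\emph{Step 3. The fixed point.} The field $y(\xi)=\Pi_{N_1}^\perp\Phi(\xi)$ has norm at most $2\le R$. Therefore
\[
 \xi\longmapsto\xi-\Pi_{N_1}\Phi(\xi)+\Pi_{N_1}u^{y(\xi)}(0)
\]
is a continuous map of $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $\xi$, and for this point $\Phi(\xi)=u^{y(\xi)}(0)$. With $\eta=0$ on $[T-\tau,T]$, we get $\Pi_{N_1}u(T)=v$ and $\|\Pi_{N_1}^\perp u(T)\|_s\le4Re^{-L}=\eps$. In all the steps, $\|\eta\|_s$ and $\|u\|_s$ are at most $K^C$.
\end{proof}

\section{Lower bound and applications}\label{sec:lower}

The lower bound is an instance of the analytic smoothing of Foias and Temam \cite{FT89}. We include the proof in order to track the dependence on the control.

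\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We first show that $\sup_{[0,T]}\|u\|_s\le K^C$. For $d\ge3$ this is assumed. For $d=2$, let $M_0=R+\|\eta\|_{L^1}$. The maximum principle for the vorticity gives $\|u\|_{L^\infty}\le CM_0$. From $\|u\otimes u\|_s\le C\|u\|_{L^\infty}\|u\|_s$ we deduce
\[
 \frac12\frac d{dt}\|u\|_s^2\le\|u\|_{s+1}\big(CM_0\|u\|_s-\nu\|u\|_{s+1}\big)+\|\eta\|_s\|u\|_s .
\]
By interpolation, $\|u\|_{s+1}\ge\|u\|_s^{1+1/s}\|u\|_0^{-1/s}$. The bracket is therefore nonpositive when $\|u\|_s\ge CM_0^{s+1}\nu^{-s}$, which proves the bound.

Now let $M=R+\|\eta\|_{L^1}+\sup_{[0,T]}\|u\|_s$. Let $\lambda\ge\max\{1,(\nu T)^{-1/2}\}$ and $\tau=1/(\nu\lambda^2)$, so that $\tau\le T$. On $[T-\tau,T]$, consider Duhamel's formula with the submultiplicative weight $\exp(\nu\lambda|k|(t-T+\tau))$. For $0\le h\le\tau$,
\[
 e^{\nu h(\lambda|k|-|k|^2)}\le e^{1/2}e^{-\nu h|k|^2/2}.
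\]
Since $E$ contains only finitely many frequencies, the terms coming from $u(T-\tau)$ and from $\eta$ have weighted norm at most $CM$. As in Lemma~\ref{lem:bvp}, the bilinear term has norm at most $C\sqrt{\tau/\nu}=C/(\nu\lambda)$.

Take $\lambda=CM/\nu+(\nu T)^{-1/2}$, with $C$ large. The contraction principle gives a solution of weighted norm at most $CM$, which coincides with $u$ by uniqueness. At time $T$ the weight is $e^{|k|/\lambda}$. Hence $\|\Pi_N^\perp u(T)\|_s\le CMe^{-N/\lambda}$, and both $M$ and $\lambda$ are at most $K^C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sob}]
Let $\|u_1\|_r\le1$ and $N=\lceil(2/\eps)^{1/(r-\sigma)}\rceil$. Then $\|\Pi_N^\perp u_1\|_\sigma\le\eps/2$ and $\|\Pi_Nu_1\|_s\le N^s$. For small $\eps$, Theorem~\ref{thm:ns} with target $\Pi_Nu_1$, radius $R=N^s$ and accuracy $\eps/2$ gives the upper bound, after enlarging $\gamma$.

For the lower bound, define $N$ by $N+1=\lfloor(2\eps)^{-1/(r-\sigma)}\rfloor$. Let $u_1$ be a multiple of $\cos((N+1)x_1)\ee_2$ with $\|u_1\|_r=1$, so that $\|u_1\|_\sigma\ge2\eps$. If $\|u(T)-u_1\|_\sigma\le\eps$, then $\|\Pi_N^\perp u(T)\|_s\ge\eps$. Theorem~\ref{thm:lower} yields $N\le K^\gamma\log(K^\gamma/\eps)$, and hence $K\ge N^{1/(2\gamma)}$ for small $\eps$. The claim follows, again after enlarging $\gamma$.
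\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Constants may now depend also on $\nu$, $r$, $\mu$ and the covariance of $\mathsf W$. We use two facts from \cite[Chapter~2]{KS12}. The measure $\mu$ is concentrated on $H^\infty$. The solution at time $1$ is a continuous function, with values in $L^2$, of the path of the noise in $C([0,1];E)$.

Choose $R\ge2$ such that $\mu\{\|u\|_r\le R\}\ge1/2$, and let $\|u_0\|_r\le R$ and $\|v\|_r\le1$. Take the control $\eta$ constructed in the proof of Theorem~\ref{thm:euler} for the target $v$, with $T=1$ and $\delta=\eps/8$. Its two schemes have size at most $M=\eps^{-C}$.

Let $w:[0,1]\to E$ be piecewise linear, with $w(0)=0$ and $\sup\|w\|_m\le\varrho\le1$, and apply the force $\eta+\dot w$. In each of the two schemes, starting at time $t_0$, replace $(U,\eta)$ by $(U+w-w(t_0),\eta+\dot w)$. We get a scheme with the same initial point. Its final point is displaced by at most $2\varrho$, and its defect increases by at most $CM^{2\kappa+1}\varrho$. On the interval between the two schemes, starting at time $t_1$, the field $z=u-w+w(t_1)$ satisfies
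\[
 \frac d{dt}\|z\|_s\le C_1\|z\|_s^2+C\varrho(1+\|z\|_s).
\]
Take $\varrho$ to be a sufficiently high fixed power of $\eps$. For small $\eps$, Proposition~\ref{prop:stab} and this inequality bound the errors after the three phases by $3\delta$, $5\delta$ and $7\delta$, respectively. Therefore $\|u(1)-v\|_s\le\eps$. Closed balls of $H^s$ are closed in $L^2$, so by density the same holds for every continuous $w$ with $w(0)=0$ and $\sup\|w\|_m\le\varrho$.

The Cameron--Martin formula, applied to a symmetric set, and the small ball estimate for Brownian motion give
\[
 \mathbb P\Big\{\sup_{t\le1}\Big\|\mathsf W(t)-\int_0^t\eta\Big\|_m\le\varrho\Big\}\ge e^{-C\|\eta\|_{L^2}^2}\,\mathbb P\Big\{\sup_{t\le1}\|\mathsf W(t)\|_m\le\varrho\Big\}\ge e^{-CM^2-C\varrho^{-2}}.
\]
Integrating over $u_0$ and using stationarity proves the lower bound.

For the upper bound, let $N=\lfloor(8\eps)^{-1/(r-s)}\rfloor$. The ball of radius $8\eps$ in $\Pi_NH^s$ has dimension at least $N^2$ and is contained in the unit ball of $H^r$. By comparison of volumes, it contains at least $2^{N^2}$ points at mutual distance at least $3\eps$. The balls of radius $\eps$ around these points are disjoint, so one of them has measure at most $2^{-N^2}$.
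\end{proof}

\end{document}
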